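\documentclass[a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{result}{Theorem}
\newtheorem{resultcor}[result]{Corollary}
\newtheorem*{definition*}{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\inv}{^{-1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\cl}{\mathrm{Cl}}

\title{The spectrum of conjugator length functions\\ of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which functions are conjugator length functions of finitely presented groups. Up to equivalence, the unbounded ones are exactly the non-decreasing, at least linear functions that have a computable approximation whose value at $n$ is raised at most exponentially often. In particular, every computable non-decreasing function that is at least linear occurs, and there is no gap between $n$ and $n^2$. Recursively presented groups give no further functions.
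\end{abstract}

\section*{Introduction}

Let $G$ be a group with a finite generating set $S$. Its conjugator length $\cl_{G,S}(n)$ is the least $N$ such that any two conjugate elements whose word norms add up to at most $n$ are conjugate by an element of norm at most $N$. Up to the equivalence $\simeq$ recalled in Section~\ref{sec:prelim}, this function does not depend on $S$, and one would like to know which functions arise. The survey \cite{BRS} gives the background.

For finitely generated groups the answer is known. Vandeputte \cite{Van} and, independently, Goffer, Mihaila and Osin \cite{GMO} proved that a non-decreasing function $f$ arises exactly when it is bounded or $f(n)\succ n$. For computable $f$ they obtain recursively presented groups.

For finitely presented groups only parts of the spectrum were known. Bridson and Riley realised all polynomials \cite{BR1}, the functions $n^\alpha$ for a dense set of $\alpha\geq2$ \cite{BR2}, and various fast-growing functions \cite{BR3}. Der\'e and Vandermeersch realised every rational exponent $\alpha\geq 2$ by a nilpotent group \cite{DV}. The most general result is due to Gillis and Wagner \cite{GW1}, who realised every at least quadratic time function of an $S$-machine, and every Dehn function. Two questions remained. Is there a finitely presented group whose conjugator length lies strictly between $n$ and $n^2$ (\cite[Problem~$1'$]{GW1}, see also \cite[Open Problem~5.1]{BRS})? And above $n^2$, must the conjugator length of a finitely presented group be the time function of an $S$-machine, or even a Dehn function \cite[Question~3]{GW2}?

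In this paper we describe the whole spectrum for finitely presented groups. The description uses the following notion.

\begin{definition*}
A non-decreasing function $\Phi:\NN\to\NN$ is \emph{admissible} if there are a computable function $\NN^2\to\NN$, $(\tau,n)\mapsto\Phi_\tau(n)$, and a constant $D$ such that for every $n$:
\begin{itemize}
\item $\Phi_\tau(n)=\Phi(n)$ for all sufficiently large $\tau$;
\item $\Phi_{\tau+1}(n)>\Phi_\tau(n)$ for at most $D^{n+1}$ values of $\tau$.
\end{itemize}
\end{definition*}

No bound is imposed on the number of decreases. Every computable non-decreasing function is admissible.

\begin{result}\label{thm:main}
For a non-decreasing function $f:\NN\to\NN$, the following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item $f\simeq\cl_G$ for some finitely presented group $G$.
\item $f\simeq\cl_G$ for some finitely generated, recursively presented group $G$.
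\item Either $f(n)\simeq1$, or $f(n)\succ n$ and $f$ is equivalent to an admissible function.
\end{enumerate}
Moreover, if these conditions hold, $f$ is unbounded, and $H$ is any recursively presented group, then $G$ in (1) may be chosen to contain $H$ in such a way that elements of $H$ are conjugate in $G$ only if they are conjugate in $H$.
\end{result}

So ``recursively presented'' can be replaced by ``finitely presented'' in the theorems of \cite{Van,GMO}. Also, every recursively presented group embeds in a finitely presented group with linear conjugator length. The first question above has a positive answer and the second a negative one:

\begin{resultcor}\label{cor:main}
Each of the following is equivalent to the conjugator length function of a finitely presented group:
\begin{enumerate}[label=(\alph*)]
\item every computable non-decreasing function $f$ with $f(n)\succ n$;
\item $n^\alpha$, whenever $\alpha\geq1$ is the limit of a computable monotone sequence of rationals;
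\item some function between $n^2$ and $n^3$ that is equivalent neither to the Dehn function of a finitely presented group nor to the time function of an $S$-machine.
\end{enumerate}
\end{resultcor}

The groups we construct have unsolvable word problem. We do not know whether (a) can always be achieved with solvable word problem.

Here is an outline of the proof. Most of the work goes into (3)$\Rightarrow$(1), in Section~\ref{sec:spectrum}. A Higman embedding creates conjugacies over which one has little control. Instead of analysing them, we distort the metric until their conjugators become short. Using a self-embedding of Higman's universal group, we build a finitely presented HNN extension in which every element of the base group has norm at most linear in its Kolmogorov complexity. A conjugator can be found by exhaustive search, so it has small complexity, however long the search takes. This reduces the problem to the study of a graph whose vertices are the conjugacy classes of the base group. We arrange that the components of this graph have diameter at most $2$, apart from a family of cycles whose lengths encode $f$. The implication (2)$\Rightarrow$(3) is a counting argument combined with the gap found in \cite{Van,GMO}, and is given in Section~\ref{sec:obstruction}.

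\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

We follow the notation of \cite{Van}; in particular $0\in\NN$. For non-decreasing functions $f_1,f_2$ we write $f_1\prec f_2$ if, for some $C\in\NN$, we have $f_1(n)\leq Cf_2(Cn+C)+C$ for all $n$. We write $f_1\simeq f_2$ if $f_1\prec f_2\prec f_1$. The word norm is $\norm{\cdot}_S$, or just $\norm{\cdot}$, and the norm of a word means the norm of the element it represents. We say that $h$ conjugates $g_1$ to $g_2$ if $hg_1h\inv=g_2$. If such an $h$ exists we write $g_1\sim g_2$, and $\cl_{G,S}(g_1,g_2)$ is the least norm of such an $h$. Thus
$$
\cl_{G,S}(n)=\max\{\cl_{G,S}(g_1,g_2)\mid g_1\sim g_2,\ \norm{g_1}_S+\norm{g_2}_S\leq n\}.
$$

A group is \emph{recursively presented} if it is given by a finite or effectively listed set of generators and a recursively enumerable set of relators. The words representing the identity then form a recursively enumerable set. A subgroup $H\leq G$ is \emph{Frattini embedded} if any two elements of $H$ that are conjugate in $G$ are conjugate in $H$. Retracts have this property.

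The only deep result we use is the following.

\begin{theorem}[Higman \cite{Hig}, see also {\cite[Section IV.7]{LS}}]\label{thm:higman}
There is a finitely presented group $U$ that contains a copy of every finitely generated, recursively presented group.
\end{theorem}

We fix such a group $U$ throughout.

\subsection{Recap on HNN extensions}

Let $B$ be a group and let $\varphi_\lambda:A_\lambda\to A'_\lambda$ be a family of isomorphisms between subgroups of $B$. Then $B$ embeds in the HNN extension
$$
G=\langle B,\ t_\lambda\mid t_\lambda gt_\lambda\inv=\varphi_\lambda(g)\text{ for all $\lambda$ and all }g\in A_\lambda\rangle .
$$

\begin{definition}
The \emph{class graph} of this extension has as vertices the conjugacy classes $[g]$ of $B$. For each $\lambda$ and each $g\in A_\lambda$ it has an edge, called a $t_\lambda$-edge, between $[g]$ and $[\varphi_\lambda(g)]$.
\end{definition}

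The next two lemmas are versions of Collins' lemma, see \cite[Section IV.2]{LS}. We include the proofs.

\begin{lemma}\label{lem:classgraph}
Let $g_1,g_2\in B$ and $k\in\NN$. The vertices $[g_1]$ and $[g_2]$ are at distance at most $k$ in the class graph if and only if $g_1$ is conjugated to $g_2$ by an element
$$
h=\beta_0t_{\lambda_1}^{\epsilon_1}\beta_1\cdots t_{\lambda_l}^{\epsilon_l}\beta_l\qquad\text{with }l\leq k,\ \beta_i\in B,\ \epsilon_i=\pm1 .
$$
\end{lemma}
\begin{proof}
A path of length $l$ gives such an $h$ by the definition of the edges. Conversely, take such an $h$ with $l$ minimal, so that its expression is reduced. If $l=0$ then $[g_1]=[g_2]$. If $l>0$, Britton's lemma gives a pinch in the trivial word $hg_1h\inv g_2\inv$, and the only candidate is $t_{\lambda_l}^{\epsilon_l}(\beta_lg_1\beta_l\inv)t_{\lambda_l}^{-\epsilon_l}$. So this element lies in $B$ and its class is joined to $[g_1]$ by an edge. We conclude by induction on $l$.
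\end{proof}

\begin{lemma}\label{lem:tree}
Suppose that $S$ is finite and consists of generators of $B$ together with the stable letters. If $g_1\sim g_2$ in $G$, then there are $p_1,p_2\in G$ with $\norm{p_i}_S\leq\norm{g_i}_S$ such that one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item some element of $p_2Bp_1\inv$ conjugates $g_1$ to $g_2$;
\item both $p_1\inv g_1p_1$ and $p_2\inv g_2p_2$ lie in $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $G$ acts without inversions on its Bass--Serre tree \cite{Ser}. Let $o$ be the base vertex, whose stabiliser is $B$. As $p$ runs through the prefixes of a shortest word for $g_i$, the vertices $po$ trace a walk from $o$ to $g_io$. Hence every vertex of the segment $[o,g_io]$ has the form $po$ with $\norm{p}_S\leq\norm{g_i}_S$.

If $g_1$ and $g_2$ are elliptic, then the midpoint of $[o,g_io]$ is a vertex $p_io$ fixed by $g_i$. This gives (ii).

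Otherwise both are hyperbolic, and $[o,g_io]$ contains a fundamental segment for the action of $g_i$ on its axis. Choose a vertex $p_1o$ of $[o,g_1o]$ on the axis of $g_1$, and let $h$ conjugate $g_1$ to $g_2$. Then $hp_1o$ lies on the axis of $g_2$. After multiplying $h$ on the left by a power of $g_2$, we may assume that $hp_1o$ is a vertex $p_2o$ of $[o,g_2o]$. Then $p_2\inv hp_1\in B$, which gives (i).
\end{proof}

\subsection{Recap on Kolmogorov complexity}

We code finite objects (integers, words, tuples) by binary strings in a fixed effective way. Fix an optimal partial computable function $V$ from binary strings onto binary strings. The Kolmogorov complexity $\kappa(v)$ of an object $v$ is the least length of a string $\omega$ with $V(\omega)=v$. We need only the following standard facts \cite[Chapter 2]{LV}.
\begin{enumerate}[label=(K\arabic*)]
\item For every partial computable $\theta$ there is a constant $C$ with $\kappa(\theta(v))\leq\kappa(v)+C$ whenever $\theta(v)$ is defined.
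\item For a fixed finite alphabet and fixed $k$ there is a constant $C$ such that every $k$-tuple of words of total length $n$ has complexity at most $Cn+C$.
\item Fewer than $2^n$ objects $v$ satisfy $\kappa(v)<n$, and the set $\{(v,n)\mid\kappa(v)<n\}$ is recursively enumerable.
\end{enumerate}

\section{Realising the admissible functions}\label{sec:spectrum}

In this section we fix an admissible function $\Phi$, with $\Phi_\tau$ and $D$ as in the definition, and a recursively presented group $H$. The group $H$ matters only for the last statement of Theorem~\ref{thm:main} and may be taken trivial on a first reading.

We first turn $\Phi$ into a family of numbers $m(w)$, which will be the lengths of the cycles in a class graph. For an integer $k\geq1$, let $\lfloor k\rfloor_3$ be the largest power of $3$ that is at most $k$.

\begin{definition}
Let $W$ be the set of triples $w=(n,\tau,r)$ with $n,\tau\in\NN$ and $r\in\{0,1\}^n$. For $j\in\NN$, put $m_j(w)=1$ if the pair $(w,n)$ appears within $j$ steps of a fixed enumeration of the set in (K3). Otherwise put
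$$
m_j(w)=\min_{\tau\leq\tau'\leq\tau+j}\lfloor\Phi_{\tau'}(n)+1\rfloor_3 .
$$
Finally, put $m(w)=\min_jm_j(w)$.
\end{definition}

The function $(j,w)\mapsto m_j(w)$ is computable. Its values are powers of $3$, so $m(w)$ divides every $m_j(w)$.

\begin{lemma}\label{lem:periods}
\begin{enumerate}[label=(\alph*)]
\item For every $w\in W$ we have $m(w)\leq\Phi(\kappa(w))+1$.
\item There is a constant $C$ such that for every $n$ some $w\in W$ satisfies $\kappa(w)\leq Cn+C$ and $m(w)\geq\Phi(n)/3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $w=(n,\tau,r)$. If $\kappa(w)<n$, then $m(w)=1$. Otherwise $m(w)\leq\Phi(n)+1\leq\Phi(\kappa(w))+1$.

(b) Let $N\leq D^{n+1}$ be the number of increases in the sequence $\Phi_0(n),\Phi_1(n),\dots$. Let $\tau$ be the index reached by the $N$-th increase, with $\tau=0$ if $N=0$. From $\tau$ onwards the sequence is non-increasing, so its minimum there is $\Phi(n)$. By (K3) there is an $r\in\{0,1\}^n$ such that $w=(n,\tau,r)$ has $\kappa(w)\geq n$. For this $w$ we have $m(w)=\lfloor\Phi(n)+1\rfloor_3\geq\Phi(n)/3$.

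A single algorithm recovers $w$ from $r$ and the binary expansion of $N$: it reads off $n$ as the length of $r$ and waits for the $N$-th increase. This input has length $O(n+1)$, so (K1) and (K2) give the bound on $\kappa(w)$.
\end{proof}

Next we introduce the kind of distortion that will make conjugators short.

\begin{definition}
Let $K$ be a subgroup of a finitely generated group $G$, with a given finite or effectively listed generating set $Y$. We call $K$ \emph{compressed} in $G$ if there is a constant $C$ such that every word $v$ in $Y^{\pm1}$ has norm at most $C\kappa(v)+C$ in $G$.
\end{definition}

The following lemma is a variation on the embedding theorem of Higman, Neumann and Neumann \cite{HNN}. Much more general results on prescribing the lengths of the elements of a subgroup are due to Olshanskii, see \cite{Ols,OS}.

\begin{lemma}\label{lem:hat}
Every recursively presented group $K$ is a compressed, Frattini embedded subgroup of a finitely generated, recursively presented group $\widehat K$.
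\end{lemma}
\begin{proof}
Let $L$ be free on $\xi_0,\xi_1,\eta$. For a binary string $\omega=\omega_1\cdots\omega_k$ put
$$
e_\omega=(\xi_{\omega_1}\cdots\xi_{\omega_k})\,\eta\,(\xi_{\omega_1}\cdots\xi_{\omega_k})\inv .
$$
These are conjugates of $\eta$ by distinct elements of $\langle\xi_0,\xi_1\rangle$, so they freely generate a subgroup of $L$. Let $\Omega$ be the recursively enumerable set of those $\omega$ for which $V(\omega)$ is defined and is a word in the generators of $K$ and their inverses. The retraction $K*L\to L$ sends $e_\omega V(\omega)$ to $e_\omega$, so the elements $e_\omega V(\omega)$ with $\omega\in\Omega$ also freely generate a subgroup. We may therefore form the HNN extension
$$
\widehat K=\langle K*L,\ d\mid de_\omega d\inv=e_\omega V(\omega)\text{ for }\omega\in\Omega\rangle ,
$$
which is recursively presented. In it, $V(\omega)=e_\omega\inv de_\omega d\inv$. Hence every word $v$ in the generators of $K$ equals a word of length at most $4\kappa(v)+4$ in $\xi_0,\xi_1,\eta,d$. So these four elements generate $\widehat K$, and $K$ is compressed.

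The retraction $K*L\to L$ kills $K$ and is injective on both associated subgroups. Hence the class of a non-trivial element of $K$ is an isolated vertex of the class graph. By Lemma~\ref{lem:classgraph}, elements of $K$ that are conjugate in $\widehat K$ are conjugate in $K*L$, and thus in its retract $K$.
\end{proof}

By Theorem~\ref{thm:higman}, the group $\widehat U$ embeds in $U$. Let $\psi:U\to\widehat U\to U$ be the composite embedding, and define
$$
T=\langle U,\ t\mid tut\inv=\psi(u)\text{ for }u\in U\rangle .
$$

\begin{lemma}\label{lem:T}
The group $T$ is finitely presented, and $U$ is compressed in $T$.
\end{lemma}
\begin{proof}
It suffices to impose the relation for the generators of $U$, so $T$ is finitely presented. The embedding $\widehat U\to U$ is Lipschitz, so by Lemma~\ref{lem:hat} the norm of $\psi(u)$ in $U$ is $O(\kappa(u)+1)$ for every word $u$. Now use $u=t\inv\psi(u)t$.
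\end{proof}

The second building block is a recursively presented group $Q$ whose conjugacy classes record the numbers $m(w)$. Like the groups in \cite{GMO}, it starts from an HNN extension of a free group. Let $F$ be free on $a,b,c$, fix a computable bijection $\nu:W\times\ZZ\to\NN_{>0}$, and put
$$
z_{w,i}=a^{\nu(w,i)}\,b\,c^{\nu(w,i)} .
$$
An element of $F$ is \emph{special} if it is conjugate in $F$ to some $z_{w,i}^k$ with $k\neq0$. All other elements of $F$, including $1$, are \emph{ordinary}.

\begin{lemma}\label{lem:free}
\begin{enumerate}[label=(\alph*)]
\item The elements $z_{w,i}$ freely generate a subgroup $E\leq F$. An element of $E$ that is conjugate to $z_{w,i}^k$ in $F$ is conjugate to it in $E$.
\item A special element determines the triple $(w,i,k)$, and it is decidable whether an element of $F$ is special.
\item Powers of ordinary elements are ordinary.
\end{enumerate}
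\end{lemma}
\begin{proof}
(a) Consider a product $(a^\lambda bc^\lambda)^{\pm1}(a^\mu bc^\mu)^{\pm1}$ of two generators of $E$ or their inverses, in which the factors are not mutually inverse. The word between the two letters $b^{\pm1}$ is one of
$$
c^\lambda a^\mu,\qquad a^{-\lambda}c^{-\mu},\qquad c^{\lambda-\mu},\qquad a^{\mu-\lambda},
$$
with $\lambda\neq\mu$ in the last two cases. It is never trivial. So no letter $b^{\pm1}$ cancels when a reduced word in the $z_{w,i}$ is reduced in $F$, which proves freeness. The same holds for cyclically reduced words and cyclic reduction.

Suppose now that a cyclically reduced word in the generators of $E$ is conjugate in $F$ to $z_{w,i}^k$. We may assume $k>0$. Its cyclic reduction in $F$ is a cyclic permutation of $(bc^{\nu(w,i)}a^{\nu(w,i)})^k$. So the word has $k$ letters, all with positive exponent. Comparing the subwords between consecutive letters $b$ shows that each of them is $z_{w,i}$.

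(b) The exponent sums of $a$ and $b$ in $z_{w,i}^k$ are $k\nu(w,i)$ and $k$. So a given element has at most one candidate triple, which we can compute and then test in the free group $F$.

(c) The element $z_{w,i}$ has exponent sum $1$ in $b$, so it is not a proper power. It therefore generates the centraliser of $z_{w,i}^k$ for $k\neq0$. Thus every root of $z_{w,i}^k$ is a non-trivial power of $z_{w,i}$, and roots of special elements are special.
\end{proof}

\begin{definition}\label{def:Q}
Let $F'$ be a second copy of $F$, and write $g\mapsto g'$ for the isomorphism $F\to F'$. Let $Q_0$ be the HNN extension of $F*F'$ with stable letters $x$, $x_g$, $x_{w,i,j}$ and relations
\begin{align*}
x\,z'_{w,i}\,x\inv&=z_{w,i+1}&&w\in W,\ i\in\ZZ,\\
x_g\,g\,x_g\inv&=g'&&g\in F\text{ ordinary},\ g\neq1,\\
x_{w,i,j}\,z_{w,i}\,x_{w,i,j}\inv&=z_{w,i+m_j(w)}&&w\in W,\ i\in\ZZ,\ j\in\NN .
\end{align*}
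Let $Q$ be the group obtained by applying Lemma~\ref{lem:hat} to $Q_0*H$.
\end{definition}

The letter $x$ conjugates the copy $E'$ of $E$ to $E$, and all other associated subgroups are infinite cyclic. By Lemma~\ref{lem:free}, $Q_0$ is indeed an HNN extension and is recursively presented. So $Q$ is finitely generated and recursively presented. Both $Q_0$ and $H$ are Frattini embedded in $Q$, and no non-trivial element of $H$ is conjugate in $Q$ to an element of $Q_0$.

\begin{lemma}\label{lem:Qclasses}
Let $k,k_1\neq0$. Then $z_{w,i}^k$ and $z_{w_1,i_1}^{k_1}$ are conjugate in $Q$ if and only if $w=w_1$, $k=k_1$ and $i\equiv i_1\pmod{m(w)}$.
\end{lemma}
\begin{proof}
The ``if'' direction follows from the third family of relations, since $m(w)=m_j(w)$ for some $j$.

For the converse we may work in $Q_0$. Let $I=i+m(w)\ZZ$, and let $X$ be the union of the conjugacy classes in $F*F'$ of the elements $z_{w,l}^k$ and $(z'_{w,l-1})^k$ with $l\in I$. An element of $F$ lies in $X$ exactly when it is conjugate in $F$ to some $z_{w,l}^k$ with $l\in I$, and similarly for $F'$. By Lemmas~\ref{lem:classgraph} and~\ref{lem:free}(b), it suffices to show that an element of an associated subgroup lies in $X$ if and only if its image does.

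For $x$, Lemma~\ref{lem:free}(a) shows that $X\cap E'$ consists of the $E'$-conjugates of the elements $(z'_{w,l-1})^k$, and $X\cap E$ of the $E$-conjugates of the elements $z_{w,l}^k$, where $l\in I$. The isomorphism $E'\to E$ maps the first set onto the second. For $x_g$, neither associated subgroup meets $X$, by Lemma~\ref{lem:free}(c). For the third family, the claim follows from Lemma~\ref{lem:free}(b) and the fact that $m(w)$ divides every $m_j(w)$.
\end{proof}

We now combine the two building blocks. Put
$$
B=T\times Q,\qquad R=\langle t\rangle\times Q\leq B,
$$
and let $\pi:B\to R$ be the retraction that kills $U$. The group $R$ is finitely generated and recursively presented, so we may fix an embedding $\iota:R\to U$. As $U$ and $Q$ commute in $B$, the formula
$$
\delta(q)=\iota(q)\,q
$$
defines a homomorphism $\delta:Q\to B$. It is injective because $\pi(\delta(q))=q$.

\begin{definition}\label{def:G}
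Let $G_\Phi$ be the HNN extension
$$
G_\Phi=\left\langle B,\ y,\ s\ \middle|\ \begin{array}{ll}y\rho y\inv=\iota(\rho)&\rho\in R\\ s\,\delta(g)\,s\inv=\delta(g')&g\in F\end{array}\right\rangle
$$
and let $\Gamma$ be its class graph. Let $S$ consist of $t,y,s$ and finite generating sets of $U$ and $Q$.
\end{definition}

The letter $y$ conjugates the stable letter $t$ back into $U$, as in Baumslag's one-relator group \cite{Bau}. For the rest of this section, norms are taken with respect to $S$.

\begin{lemma}\label{lem:fp}
The group $G_\Phi$ is finitely presented.
\end{lemma}
\begin{proof}
A presentation on $S$ consists of the relations of $Q$ together with finitely many others: the relations of $T$, the commutators of generators of $T$ with generators of $Q$, and the relations of Definition~\ref{def:G} for generators of $R$ and $F$. Let $v(q_1,\dots,q_k)$ be a relator of $Q$. The relations $yq_iy\inv=\iota(q_i)$ make it conjugate to $v(\iota(q_1),\dots,\iota(q_k))$, which is trivial by the relations of $U$. So the relations of $Q$ are redundant.
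\end{proof}

\begin{lemma}\label{lem:Bcompressed}
The subgroup $B$ is compressed in $G_\Phi$.
\end{lemma}
\begin{proof}
Let $\beta$ be a word in the generators of $B$. Using $tu=\psi(u)t$ and $ut\inv=t\inv\psi(u)$, an algorithm rewrites $\beta$ as $t^{-k}ut^lq$, where $u$ and $q$ are words in the generators of $U$ and $Q$ respectively. In $G_\Phi$ we then have
$$
\beta=y\inv\iota(t^{-k})y\cdot u\cdot y\inv\iota(t^lq)y .
$$
Words for $\iota(t^{-k})$, $u$ and $\iota(t^lq)$ in the generators of $U$ can be computed from $\beta$. By (K1) they have complexity at most $\kappa(\beta)+O(1)$. By Lemma~\ref{lem:T}, each of them has norm $O(\kappa(\beta)+1)$.
\end{proof}

It follows that a bounded number of factors from $B$ in a conjugator can always be chosen at linear cost.

\begin{lemma}\label{lem:search}
There is a constant $C$ with the following property. If $g_1,g_2,h_0,h_1,h_2,h_3\in G_\Phi$ and some element of $h_0Bh_1Bh_2Bh_3$ conjugates $g_1$ to $g_2$, then
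$$
\cl_{G_\Phi,S}(g_1,g_2)\leq C\Big(1+\norm{g_1}+\norm{g_2}+\sum_{i=0}^3\norm{h_i}\Big).
$$
\end{lemma}
\begin{proof}
Consider the following algorithm. Given words for $g_1,g_2,h_0,\dots,h_3$, it runs through all triples $(\beta_1,\beta_2,\beta_3)$ of words in the generators of $B$, and in parallel enumerates the words that are trivial in $G_\Phi$. It outputs the first triple for which it finds that $h_0\beta_1h_1\beta_2h_2\beta_3h_3$ conjugates $g_1$ to $g_2$.

Apply the algorithm to shortest words for the six given elements, and let $N$ be their total length. By hypothesis it halts. By (K1) and (K2), the words it outputs satisfy $\kappa(\beta_i)=O(N+1)$. Lemma~\ref{lem:Bcompressed} gives $\norm{\beta_i}=O(N+1)$, so the conjugator found has norm $O(N+1)$. None of the implied constants depends on the six elements.
\end{proof}

It remains to understand $\Gamma$. For $w\in W$ and $k\neq0$, put
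$$
Z_{w,k}=\{[\delta(z_{w,i}^k)]\mid i\in\ZZ\}.
$$
We give $\ZZ/m\ZZ$ the word metric for the generator $1$.

\begin{proposition}\label{prop:graph}
\begin{enumerate}[label=(\alph*)]
\item The sets $Z_{w,k}$ are the vertex sets of pairwise distinct components of $\Gamma$, and $i\mapsto[\delta(z_{w,i}^k)]$ induces an isometry $\ZZ/m(w)\ZZ\to Z_{w,k}$.
\item Every other component of $\Gamma$ has diameter at most $2$.
\item The subgroup $\delta(H)$ is Frattini embedded in $G_\Phi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Call a vertex \emph{diagonal} if it has the form $[\delta(q)]$ with $1\neq q\in Q$. Projecting $B$ onto $Q$ shows that $[\delta(q_1)]=[\delta(q_2)]$ if and only if $q_1$ and $q_2$ are conjugate in $Q$.

No $y$-edge meets a diagonal vertex $[\delta(q)]$. Indeed, $\delta(q)$ is not conjugate in $B$ to an element of $U$, because $\pi(\delta(q))\neq1$. Suppose it is conjugate to $t^lq_1\in R$. Projecting onto $T$ shows that $\iota(q)$ is conjugate to $t^l$. The exponent sum of $t$ then gives $l=0$, so $\iota(q)=1$, a contradiction. On the other hand, both ends of an $s$-edge are diagonal, except for a loop at $[1]$. So the vertices of a component are either all diagonal or all non-diagonal.

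Consider a non-diagonal component. Each of its edges that is not a loop joins $[\rho]$ to $[\iota(\rho)]$ for some $1\neq\rho\in R$. We claim that $[\iota(\rho)]$ is the only neighbour of $[\rho]$. As $\pi(\rho)\neq1$, the class $[\rho]$ does not meet $U$. So every edge at $[\rho]$ leads to $[\iota(\rho_1)]$ for some $\rho_1\in R\cap[\rho]$. Since $R$ is a retract of $B$, the elements $\rho$ and $\rho_1$ are conjugate in $R$, and hence $[\iota(\rho_1)]=[\iota(\rho)]$. This proves the claim. Both ends of the middle edge of a geodesic of length $3$ would have at least two neighbours, so the component has diameter at most $2$.

Now consider the $s$-edge between $[\delta(g)]$ and $[\delta(g')]$. If $g$ is ordinary, then $g\sim g'$ in $Q$ and the edge is a loop. If $g$ is conjugate in $F$ to $z_{w,i}^k$, then $g'\sim(z'_{w,i})^k\sim z_{w,i+1}^k$ in $Q$, so the edge joins $[\delta(z_{w,i}^k)]$ to $[\delta(z_{w,i+1}^k)]$. Together with Lemma~\ref{lem:Qclasses}, this proves (a). It also shows that every other diagonal component has a single vertex, which completes the proof of (b).

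Finally, let $1\neq h\in H$. Since $h$ is not conjugate in $Q$ to an element of $Q_0$, the diagonal vertex $[\delta(h)]$ lies in no $Z_{w,k}$, so it is alone in its component. Suppose that $h_1\in H$ and $\delta(h)\sim\delta(h_1)$ in $G_\Phi$. Lemma~\ref{lem:classgraph} gives $[\delta(h)]=[\delta(h_1)]$. So $h$ and $h_1$ are conjugate in $Q$, and hence in $H$. This proves (c).
\end{proof}

We can now bound the conjugator length from below. The number $m(w)$ need not be computable from $w$, so we use a pair of points that are opposite on the cycle whatever the value of $m(w)$ turns out to be.

\begin{proposition}\label{prop:lower}
$\cl_{G_\Phi}(n)\succ\Phi(n)$.
\end{proposition}
\begin{proof}
Given $n$, choose $w$ as in Lemma~\ref{lem:periods}(b). Put
$$
i=\frac{m_0(w)-1}2,\qquad g_1=\delta(z_{w,0}),\qquad g_2=\delta(z_{w,i}).
$$
Words for $g_1$ and $g_2$ in the generators of $B$ can be computed from $w$. By (K1) and Lemma~\ref{lem:Bcompressed}, there is a constant $C$, independent of $n$, with $\norm{g_1}+\norm{g_2}\leq Cn+C$.

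The number $m_0(w)$ is an odd multiple of $m(w)$, so $i\equiv(m(w)-1)/2\pmod{m(w)}$. By Proposition~\ref{prop:graph}(a), the vertices $[g_1]$ and $[g_2]$ are at distance exactly $(m(w)-1)/2$ in $\Gamma$. By Lemma~\ref{lem:classgraph}, we have $g_1\sim g_2$, and every word for a conjugator contains at least $(m(w)-1)/2$ letters $y^{\pm1},s^{\pm1}$. Therefore
$$
\cl_{G_\Phi,S}(Cn+C)\geq\frac{m(w)-1}2\geq\frac{\Phi(n)}6-\frac12 ,
$$
as required.
\end{proof}

The upper bound follows by applying Lemma~\ref{lem:search} to each type of component.

\begin{proposition}\label{prop:upper}
$\cl_{G_\Phi}(n)\prec n+\Phi(n)$.
\end{proposition}
\begin{proof}
Let $g_1\sim g_2$ with $\norm{g_1}+\norm{g_2}\leq n$, and take $p_1,p_2$ as in Lemma~\ref{lem:tree}. In case (i) there is a conjugator in $p_2Bp_1\inv$, and Lemma~\ref{lem:search} gives one of norm $O(n+1)$.

In case (ii), put $\beta_i=p_i\inv g_ip_i\in B$. By Lemma~\ref{lem:classgraph}, the vertices $[\beta_1]$ and $[\beta_2]$ lie in the same component of $\Gamma$. If this component has diameter at most $2$, the same lemma gives a conjugator from $g_1$ to $g_2$ in $p_2Bh_1Bh_2Bp_1\inv$ for some $h_1,h_2\in\{1,y^{\pm1},s^{\pm1}\}$. Again Lemma~\ref{lem:search} gives one of norm $O(n+1)$.

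By Proposition~\ref{prop:graph}, the remaining possibility is that the component is some $Z_{w,k}$. We first bound $\kappa(w)$. Given a word for $g_1$, an algorithm can search for a triple $(w_1,i_1,k_1)$ with $k_1\neq0$ and $g_1\sim\delta(z_{w_1,i_1}^{k_1})$ in $G_\Phi$, and output $w_1$. In our situation the search halts, and $w_1=w$ by Lemma~\ref{lem:classgraph} and Proposition~\ref{prop:graph}(a). So (K1) and (K2) give $\kappa(w)\leq Cn+C$ for a uniform constant $C$. By Lemma~\ref{lem:periods}(a),
$$
m(w)\leq\Phi(Cn+C)+1 .
$$

Write $[\beta_1]=[\delta(z_{w,i}^k)]$ and $[\beta_2]=[\delta(z_{w,i+l}^k)]$ with $0\leq l<m(w)$. The fixed element $\sigma=\delta(x)s$ satisfies
$$
\sigma\,\delta(z_{w,j})\,\sigma\inv=\delta(xz'_{w,j}x\inv)=\delta(z_{w,j+1})\qquad\text{for all }j\in\ZZ .
$$
Hence some element of $p_2B\sigma^lBp_1\inv$ conjugates $g_1$ to $g_2$. Since $\norm{\sigma^l}\leq\norm{\sigma}\,\Phi(Cn+C)$, Lemma~\ref{lem:search} gives a conjugator of norm $O(1+n+\Phi(Cn+C))$.
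\end{proof}

\section{The Obstruction}\label{sec:obstruction}

In this section we show that no other functions occur, and complete the proofs. One restriction holds for all finitely generated groups.

\begin{theorem}[{\cite[Theorem 1]{Van}, \cite[Theorem 1.3]{GMO}}]\label{thm:gap}
If $G$ is finitely generated, then $\cl_G$ is bounded or $\cl_G(n)\succ n$.
\end{theorem}

The other comes from the presentation.

\begin{proposition}\label{prop:admissible}
If $G$ is recursively presented and $S$ is a finite generating set, then $\cl_{G,S}$ is admissible.
\end{proposition}
\begin{proof}
The function $\cl_{G,S}$ is non-decreasing. Enumerate the triples $(v_1,v_2,h)$ of words in $S^{\pm1}$ with $hv_1h\inv=v_2$ in $G$. Call a pair $(v_1,v_2)$ \emph{active} at time $\tau$ if some triple $(v_1,v_2,h)$ has appeared within $\tau$ steps. In that case let $c_\tau(v_1,v_2)$ be the least length of $h$ in the triples that have appeared. Let $\Phi_\tau(n)$ be the maximum of $c_\tau(v_1,v_2)$ over the active pairs of total length at most $n$, and $0$ if there are none. This is a computable function of $(\tau,n)$.

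A pair becomes active if and only if $v_1\sim v_2$. From then on, $c_\tau(v_1,v_2)$ is non-increasing in $\tau$ and eventually equals $\cl_{G,S}(v_1,v_2)$. There are finitely many pairs of total length at most $n$, so $\Phi_\tau(n)=\cl_{G,S}(n)$ for large $\tau$. Moreover, $\Phi_\tau(n)$ can increase only when one of these pairs becomes active. This happens at most once for each pair, and there are at most $(2|S|+2)^{n+1}$ pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implication (1)$\Rightarrow$(2) is trivial, and (2)$\Rightarrow$(3) follows from Theorem~\ref{thm:gap} and Proposition~\ref{prop:admissible}.

Assume (3). If $f(n)\simeq1$, take the trivial group. Otherwise $f\simeq\Phi$ for an admissible $\Phi$ with $\Phi(n)\succ n$, so that $n+\Phi(n)\simeq\Phi(n)$. The group $G_\Phi$ is finitely presented by Lemma~\ref{lem:fp}, and $\cl_{G_\Phi}\simeq\Phi\simeq f$ by Propositions~\ref{prop:lower} and~\ref{prop:upper}. It contains a Frattini embedded copy of $H$ by Proposition~\ref{prop:graph}(c).
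\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(a) The approximation $\Phi_\tau=f$ shows that $f$ is admissible.

(b) Let $(\alpha_\tau)$ be a computable monotone sequence of rationals with limit $\alpha$. We may assume $\alpha_\tau\geq1$. Put $\Phi_\tau(n)=\lfloor n^{\alpha_\tau}\rfloor$. For fixed $n$ this is a bounded monotone sequence of integers. It stabilises at a value $\Phi(n)\in[n^\alpha-1,n^\alpha]$ and increases at most $n^\alpha$ times. Each $\Phi_\tau$ is non-decreasing in $n$, hence so is $\Phi$. Thus $\Phi$ is admissible and $\Phi(n)\simeq n^\alpha\succ n$.

(c) Let $A\subset\NN$ be recursively enumerable but not recursive, and put $\alpha=2+\sum_{i\in A}4^{-i-1}$. This number lies between $2$ and $3$ and is not computable, and (b) applies to it. Suppose that a Dehn function of a finite presentation, or a time function of an $S$-machine, is equivalent to $n^\alpha$, and call this function $\Delta$. (Since $\alpha>1$, it does not matter whether the equivalence allows an additive linear term.) Then there is a constant $C$ with $n^\alpha/C\leq\Delta(n)\leq Cn^\alpha$ for all large $n$. In particular $\Delta$ has a computable upper bound, so $\Delta(n)$ can be computed by inspecting the finitely many diagrams or computations within that bound. But then $\log\Delta(n)/\log n$ approximates $\alpha$ to within $\log C/\log n$ for all large $n$. This makes $\alpha$ computable, a contradiction.
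\end{proof}

\end{document}
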